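\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[letterpaper,margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notat}[thm]{Notation}
\newtheorem{ctn}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\ovU}{\overline{U}}
\newcommand{\ovF}{\overline{\FF}_q}
\newcommand{\bg}{\mathbf{g}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
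\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Polynomial twist families]{The distribution of unit roots in polynomial families of Artin--Schreier twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take a smooth affine variety over a fixed finite field of characteristic $p$, and take a polynomial $F$ over its coordinate ring. Under a mild condition on $F$, we show that Frobenius on the $p$-adic \'etale cohomology of the twist $z^p-z=F(g)$ is Haar distributed within its residue class as $g$ varies. These families can be polynomially thin, and their ramification locus does not grow.

For curves, this gives the Cohen--Lenstra--Gerth law at every level for $p$-class groups in polynomial families ramified at as few as two places. In characteristic $2$, it shows that $100\%$ of the integral fibers of the elliptic surface $y^2+xy=x^3+F(X)x^2+b$ have rank $0$, where $b$ is a nonzero constant.
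\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Smith \cite{SmiI, SmiII} found the distribution of $\ell^\infty$-Selmer groups in many degree $\ell$ twist families. His method needs a typical twist to ramify at many primes, and it needs the freedom to exchange these primes for others without leaving the family. Two natural kinds of family are therefore out of its reach: twists ramified at a bounded number of primes, and twists by the values of a polynomial.

In this paper we treat both kinds at once in the case where $\ell$ is the characteristic $p$. The constant field is fixed throughout, and the base may have any dimension. The main result is the equidistribution statement Theorem \ref{thm:main}.

There are two limits to what we prove. We obtain nothing for the corresponding families over number fields. And we only control cohomology of slope zero, so our results on ranks concern isotrivial abelian varieties.

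We give the applications first. They share the following terminology.

\begin{defn}
\label{defn:admissible}
Take $A$ to be a finitely generated $\FF_p$-algebra. The \emph{weight} of a monomial $X^\mu=X_1^{\mu_1}\cdots X_r^{\mu_r}$ is the sum of all the base $p$ digits of $\mu_1,\dots,\mu_r$. We call $F\in A[X_1,\dots,X_r]$ \emph{admissible} if, among the monomials of greatest weight occurring in $F$, there is an $X^\mu$ such that
\begin{enumerate}
\item some $\mu_i$ is prime to $p$, and
\item none of $X^{p\mu},X^{p^2\mu},\dots$ occurs in $F$.
\end{enumerate}

Fix any chain $V_1\subseteq V_2\subseteq\cdots$ of finite subgroups with union $A^r$. The \emph{density} of a set $Z\subseteq A^r$ is the limit of $\#(Z\cap V_j)/\#V_j$.
\end{defn}

A nonconstant polynomial is admissible whenever none of its nonconstant monomials $X^\mu$ is a $p$th power. Some hypothesis is needed, since $F=X^p-X$ produces only the trivial twist. For a ring of $S$-integers, the natural choice of $V_j$ is the set of tuples with poles of order at most $j$.

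\subsection{Ranks of elliptic curves in polynomial twist families}

Goldfeld's conjecture predicts that $100\%$ of the quadratic twists of an elliptic curve over $\QQ$ have analytic rank at most $1$. The version for Selmer coranks is due to Smith \cite{SmiI, Smi25}, and a proof of the analytic version has been announced in \cite{OAI}; see also \cite{BT}.

The twists by the values of a polynomial are the fibers of an isotrivial elliptic surface. Following Silverman \cite{Sil}, one expects that $100\%$ of the fibers of an elliptic surface have rank at most one more than the generic rank. Over $\QQ$, we know of no squarefree polynomial of degree at least $2$ for which this has been proved for the twists by its integer values. These values form a set of density zero, and Goldfeld's conjecture says nothing about them.

\begin{thm}
\label{thm:elliptic}
Take $K$ to be a global function field of characteristic $2$ with constant field $\FF_q$. Take $A$ to be its ring of $S$-integers, where $S$ is any nonempty finite set of places. Choose $b\in\FF_q^\times$ and an admissible $F\in A[X_1,\dots,X_r]$. Then
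\[E_g\colon\ y^2+xy=x^3+F(g)x^2+b\]
has rank $0$ over $K$ for $100\%$ of $g\in A^r$.
\end{thm}

The curve $E_g$ is the twist of the ordinary curve $y^2+xy=x^3+b$ by the extension $z^2+z=F(g)$. So the theorem is a special case of the next one. For $f\in A$, write $K_f=K[z]/(z^p-z-f)$.

\begin{thm}
\label{thm:abelian}
Take $K$, $A$, and $F$ as above, but in any characteristic $p$. Take $\mathcal{A}$ to be an abelian variety over $\FF_q$ whose simple factors all have positive $p$-rank. Then
\[\rank \mathcal{A}\big(K_{F(g)}\big)=\rank \mathcal{A}(K)\]
for $100\%$ of $g\in A^r$.
\end{thm}

\begin{rmk}
These families are thin. Take $F=X^e$ with $e$ prime to $p$, and suppose $K$ has $T$ twists that are unramified outside $S$ and satisfy a given bound on their conductor at each place of $S$. Then only $O\big(T^{p/(e(p-1))}\big)$ of them belong to the family.
\end{rmk}

\subsection{Class groups with a fixed set of ramified places}

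The distribution of the $2$-class group of $\QQ(\sqrt{-\ell})$, as $\ell$ varies over the primes, is a problem going back to Cohn and Lagarias \cite{CL}. Koymans \cite{Koy} found the distribution of the $16$-rank using spins of prime ideals \cite{FIMR}, but the full distribution is unknown. In our setting we can handle every level with a bounded number of ramified places.

\begin{notat}
Take $\zeta$ to be a primitive $p$th root of unity, and take $\OO=\Z_p[\zeta]$ and $\omega=\zeta-1$. If $K=\FF_q(t)$, the $p$-primary part $\Cl_f$ of the degree zero class group of $K_f$ is an $\OO$-module. We write
\[r_{\omega^k}(f)=\dim_{\FF_p}\ \omega^{k-1}\Cl_f\big/\omega^k\Cl_f.\]
Take $P(j\,|\,n)$ to be the probability that a uniformly random $n\times n$ matrix over $\FF_p$ has corank $j$.
\end{notat}

\begin{thm}
\label{thm:class}
Take $S$ to be a finite set of at least two places of $K=\FF_q(t)$ that contains $\infty$. Take $A$ to be the ring of $S$-integers, and take $F$ to be admissible. Given integers $r_1\ge r_2\ge\dots\ge r_j\ge0$ with $r_1=\#S-1$, the set of $g\in A^r$ satisfying
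\[r_{\omega^k}(F(g))=r_k\quad\text{for all }k\le j\]
has density $\prod_{k=1}^{j-1}P(r_{k+1}\,|\,r_k)$.
\end{thm}

These are the transition probabilities of the Cohen--Lenstra--Gerth heuristic \cite{Ger}, which Smith established for the family of all imaginary quadratic fields. If $\#S=2$, the theorem says that $\Cl_{F(g)}\cong\OO/\omega^k$ with probability $(p-1)p^{-k}$ for each $k\ge1$.

\subsection{Equidistribution of Frobenius}

\begin{notat}
\label{notat:main}
Take $U=\operatorname{Spec}A$ to be a smooth, geometrically connected affine variety of dimension $d\ge1$ over $\FF_q$, and take $\ovU$ to be its base change to $\ovF$. Take $\cV$ to be a lisse sheaf of free $\Z_p$-modules on $U$. We assume that $\cV/p$ is absolutely irreducible on $\ovU$; the constant sheaf $\Z_p$ is an example.

Fix a basis of $H=H^d_c(\ovU,\cV/p)$. Take $m$ to be the dimension of $H$ and $M_0$ to be the matrix of geometric Frobenius. Define
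\[\sM=\{M\in\Mat_m(\OO)\,:\,M\equiv M_0\bmod\omega\}\quad\text{and}\quad\Gamma=1+\omega\Mat_m(\OO),\]
and give $\sM$ its Haar probability measure.

For $f\in A$, take $\cL_f$ to be the rank one Artin--Schreier sheaf of $\OO$-modules attached to $f$. As we recall in Section \ref{sec:frob}, the module $H^d_c(\ovU,\cV\otimes\cL_f)$ is free over $\OO$, and its reduction is $H$. Lifting the basis of $H$, we find that Frobenius has a matrix $M(f)\in\sM$. It is well defined up to conjugation by $\Gamma$.
\end{notat}

\begin{thm}
\label{thm:main}
Take $F\in A[X_1,\dots,X_r]$ to be admissible, and take $\Phi\colon\sM\to\mathbb{C}$ to be a continuous function invariant under conjugation by $\Gamma$. Then
\[\lim_{j\to\infty}\ \frac1{\#V_j}\sum_{g\in g_0+V_j}\Phi\big(M(F(g))\big)=\int_{\sM}\Phi,\]
and the convergence is uniform in $g_0\in A^r$.
\end{thm}

The equidistribution theorems of Deligne and of Katz and Sarnak \cite{KS} let $q$ tend to infinity. With $q$ fixed, Haar measure on $\ell$-adic matrices was proposed as a model for Frobenius by Friedman and Washington \cite{FW}. The closest result with $q$ fixed that we know of is due to Koymans, Pagano, and Shusterman \cite{KPS}, who apply Smith's method to the nonvanishing of quadratic $L$-functions over $\FF_q(t)$. Their twists are tame, and they ramify at a growing number of places.

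If $\cV=\Z_p$, the eigenvalues of $M(f)$ are the $p$-adic units among the reciprocal zeros and poles of
\[L(f,T)=\prod_{x\in|U|}\big(1-\zeta^{\operatorname{Tr}f(x)}T^{\deg x}\big)^{-1},\]
where the trace is taken down to $\FF_p$; see \cite{EK}. These are the \emph{unit roots} of the exponential sum attached to $f$.

\begin{cor}
\label{cor:sums}
Take $F$ to be admissible, and fix a finite subset of $\overline{\QQ}_p$. For $100\%$ of $g\in A^r$, the unit roots of $L(F(g),T)$ are simple and lie outside this set.
\end{cor}

On a split torus there is exactly one unit root, and Adolphson and Sperber \cite{AS} give a hypergeometric formula for it. Theorem \ref{thm:main} shows that it is equidistributed in $1+\omega\OO$.

\subsection{An overview of the method}

\subsubsection{Cubes of twists}
We take from \cite[Section 7]{SmiI} the idea that the twists at the vertices of a large cube are related modulo a high power of $\omega$. Our cubes are additive. If $F$ has weight $w$, then the $kw$-fold differences of $g\mapsto M(F(g))$ are divisible by $\omega^k$, and their leading digit is a multilinear form in the directions of the cube. By Weyl differencing, it suffices to show that this form has large analytic rank in the sense of Gowers and Wolf \cite{GW}.

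\subsubsection{A replacement for the Chebotarev density theorem}
Smith controls the corresponding top order term by varying primes. We have no primes to vary, and we use base $p$ digits instead.

The multilinear form can be written in terms of a map $\tau$ from $A$ to a matrix algebra. For $U=\mathbb{G}_m$, this map takes a Laurent polynomial to its constant term. In general it satisfies
\[\tau\big(b^{p^s}a\big)=\tau\big(b^{p^s}\big)\,\tau(a)\quad\text{for large }s,\]
by the mechanism behind Christol's theorem \cite{Chr}. Think of $a^{p^s}$ as the function $a$ placed at level $s$. If $\tau(a)=0$, then a product containing this factor is killed by $\tau$ unless another factor sits at a nearby level.

We take the directions of our cube to be products of many such factors, placed at very sparse levels. The multilinear form is a sum over all ways of shifting the directions against each other. We arrange for only one relative shift to give every factor a partner. This produces an arbitrarily large diagonal inside the form, whatever $U$, $\cV$, and $F$ may be.

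\subsection{The organization of this paper}
Section \ref{sec:notat} fixes notation. The map $\tau$ is introduced in Section \ref{sec:cartier}, and it is related to Frobenius in Section \ref{sec:frob}. In Section \ref{sec:cubes}, we reduce Theorem \ref{thm:main} to the existence of a diagonal, which we construct in Section \ref{sec:diag}. The applications are derived in Section \ref{sec:apps}.

\section{Notation}
\label{sec:notat}

We keep Notation \ref{notat:main} throughout. The ring $A$ is an infinite domain. We write $\phi$ for the $p$th power map, $\Omega$ for the module of differential $d$-forms on $U$, and $C_\Omega$ for the Cartier operator on $\Omega$. Unadorned tensor products of $\FF_p$-vector spaces are over $\FF_p$.

Given $f\in A$, choose $\xi$ with $\xi-\xi^p=f$, and set $\langle\sigma,f\rangle=\sigma\xi-\xi\in\FF_p$ for $\sigma\in\pi_1(U)$. This pairing is additive in both arguments. The sheaf $\cL_f$ corresponds to the character $\sigma\mapsto\zeta^{\langle\sigma,f\rangle}$.

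For $n\ge1$, we take $[n]=\{1,\dots,n\}$ and
\[R_n=\FF_p[y_1,\dots,y_n]/(y_1^2,\dots,y_n^2).\]
We write $y_B=\prod_{i\in B}y_i$ for $B\subseteq[n]$, and we write $y$ for $y_{[n]}$.

Given a function $\Psi$ between abelian groups, we set $\Delta_h\Psi(g)=\Psi(g+h)-\Psi(g)$. Given also a tuple $\bg=(g_1,\dots,g_n)$, we write $\Delta_B$ for $\prod_{i\in B}\Delta_{g_i}$.

Finally, we take
\[\mathfrak{b}=\{YM_0-M_0Y\,:\,Y\in\Mat_m(\FF_p)\}.\]

\section{Cartier operators and the transfer map}
\label{sec:cartier}

\begin{defn}
\label{defn:cartier}
Given a lisse $\FF_p$-sheaf $\cF$ on $U$, take $\cE_\cF$ to be the finite projective $A$-module of sections of $\cF\otimes\OO_U$, with its $p$-linear endomorphism $\phi$. Take $\cD_\cF=\Hom_A(\cE_\cF,\Omega)$, and define an operator $C$ on it by
\[(C\eta)(e)=C_\Omega\big(\eta(\phi e)\big).\]
It satisfies $C(a^p\eta)=aC\eta$ for $a\in A$. When $\cF=\cV/p$, we write these modules as $\cE$ and $\cD$.
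\end{defn}

The operator $C$ is contracting. We recall the argument, which is due to Anderson \cite{And}; see also \cite{BB}. Choose generators $t_1,t_2,\dots$ of the $\FF_p$-algebra $A$ and generators $\eta_1,\eta_2,\dots$ of the $A$-module $\cD$, both finite in number. For $x\ge0$, take $\cD_x$ to be the finite group spanned by the $t^\alpha\eta_i$ with $\max_j\alpha_j\le x$. We have $C(t^{p\alpha+\alpha'}\eta_i)=t^\alpha C(t^{\alpha'}\eta_i)$, so there is a constant $x_0$ with
\begin{equation}
\label{eq:contract}
C^s(\cD_x)\subseteq\cD_{x/p^s+x_0}\quad\text{for all }x,s\ge0.
\end{equation}

It follows that every orbit of $C$ is finite and that the set $W$ of periodic elements is finite. By Fitting's lemma, $\cD$ is the direct sum of $W$ and the set of elements killed by a power of $C$. Both summands are $\FF_q$-subspaces. Take $\pr\colon\cD\to W$ to be the projection, which commutes with $C$. We write $\End W$ for the algebra of $\FF_q$-linear endomorphisms, and we fix a positive multiple $\nu$ of $[\FF_q:\FF_p]$ such that $C^\nu=1$ on $W$.

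\begin{defn}
The \emph{transfer map} $\tau\colon A\to\End W$ is the $\FF_q$-linear map defined by
\[\tau(a)\eta=\pr(a\eta).\]
We write $A_0$ for its kernel.
\end{defn}

Since $C\pr(a^p\eta)=\pr(aC\eta)$, we have
\begin{equation}
\label{eq:shift}
\tau(a^p)=C^{-1}\tau(a)C.
\end{equation}

\begin{prop}
\label{prop:factor}
Given a finite set $\Sigma\subseteq A$ and an integer $h$, there is an integer $L\geq 1$ with the following property. Take $l\ge0$, and take $x$ to be a product of at most $h$ elements of the form $a^{p^e}$ with $a\in\Sigma$ and $0\le e\le l$. Then
\[\tau(x'x)=\tau(x')\,\tau(x)\quad\text{for all }x'\in A^{p^{l+L}}.\]
\end{prop}

\begin{proof}
There is $x_1$ depending only on $\Sigma$ and $h$ such that $xW\subseteq\cD_{x_1p^l}$. By \eqref{eq:contract}, $C^l(xW)$ lies in the finite set $\cD_{x_1+x_0}$. Choose $L$ so that $C^L(1-\pr)$ kills this set.

For $\eta\in W$, the element $\eta'=x\eta-\tau(x)\eta$ is then killed by $C^{l+L}$. If $x'=b^{p^{l+L}}$, we have $C^{l+L}(x'\eta')=b\,C^{l+L}\eta'=0$. So $\pr(x'\eta')=0$, which is the claim.
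\end{proof}

The next result is the only place where we use the irreducibility of $\cV/p$.

\begin{prop}
\label{prop:onto}
For every nonzero $c\in A$, we have $\tau(cA)=\End W$.
\end{prop}

\begin{proof}
Take $\mathcal{T}=\tau(cA)$. Given $a,b\in cA$ and a large multiple $s$ of $\nu$, Proposition \ref{prop:factor} and \eqref{eq:shift} give $\tau(b)\tau(a)=\tau(b^{p^s}a)$. So $\mathcal{T}$ is a subalgebra of $\End W$, possibly without unit.

By Burnside's theorem on irreducible matrix algebras, it suffices to show that $\mathcal{T}\eta=W$ for all nonzero $\eta\in W$, and that this remains true over every finite extension of $\FF_q$. Extending the constant field of $U$ replaces $W$ and $\mathcal{T}$ by their scalar extensions, and it preserves our hypotheses. Since $\nu$ may be replaced by any of its multiples, we may thus assume that $q=p^\nu$.

Choose a nonzero $\eta\in W$, and take
\[\cD'=\sum_{s\ge0}C^{s\nu}(cA\eta).\]
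This is a nonzero $A$-submodule of $\cD$ that is stable under $C^\nu$. We have $\pr\cD'=\mathcal{T}\eta$, so it suffices to show that $\cD'=\cD$.

Take $K$ to be the fraction field of $A$, and take $\mathcal{N}$ to be the annihilator of $\cD'$ in $\cE\otimes_AK$. For $e\in\mathcal{N}$, $\eta'\in\cD'$, and $a\in A$, we have
\[C_\Omega^\nu\big(a\cdot\eta'(\phi^\nu e)\big)=\big(C^\nu(a\eta')\big)(e)=0.\]
The Cartier pairing is nondegenerate, so $\eta'(\phi^\nu e)=0$. Hence $\mathcal{N}$ is stable under $\phi^\nu$.

Writing $\rho$ for the representation underlying $\cV/p$, we have $\cE\otimes_AK^{\mathrm{sep}}=\rho\otimes K^{\mathrm{sep}}$. A subspace of this space that is stable under the $q$th power map is defined over $\FF_q$, as can be seen from its reduced echelon basis. So $\mathcal{N}$ comes from a proper subrepresentation of $\rho\otimes\FF_q$, and it must be zero. We conclude that $c'\cD\subseteq\cD'$ for some nonzero $c'\in A$.

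It remains to check that, at each closed point of $U$, the submodule $C^s(c'\cD)$ generates the stalk of $\cD$ for all large $s$. This may be checked over the completed strict henselization $\ovF[[u_1,\dots,u_d]]$. There $(\cD,C)$ is a direct sum of copies of $(\Omega,C_\Omega)$. If the monomial $u^\alpha$ occurs in $c'$ and $p^s>\max_j\alpha_j$, then
\[C_\Omega^s\Big(c'\cdot\prod_ju_j^{p^s-1-\alpha_j}\cdot du_1\wedge\dots\wedge du_d\Big)\]
has nonzero constant term, and so it generates $\Omega$.
\end{proof}

\begin{cor}
\label{cor:pairs}
Suppose $W\ne0$.
\begin{enumerate}
\item The elements $\tau(ab)$ with $a,b\in A_0$ generate $\End W$ as a group.
\item There are $a_*,b_*\in A_0$ such that
\[\tau(a_*b_*)\ne0\quad\text{and}\quad\tau\big(a_*b_*^{p^e}\big)=0\ \text{ for all }e\ge1.\]
\end{enumerate}
\end{cor}

\begin{proof}
Suppose the homomorphism $\lambda\colon\End W\to\FF_p$ kills all the elements in (1). Since $A_0$ has finite index in $A$, the bilinear form $\lambda(\tau(ab))$ on $A$ has finite rank. Its radical is then an ideal of finite index, so it contains some $c\ne0$. Proposition \ref{prop:onto} gives $\lambda=0$, and (1) follows.

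For (2), choose $a,b\in A_0$ with $\tau(ab)\ne0$. By Proposition \ref{prop:factor}, $\tau(ab^{p^e})$ vanishes for large $e$. Take the largest $e$ for which it does not vanish, and set $a_*=a$ and $b_*=b^{p^e}$. The latter lies in $A_0$ by \eqref{eq:shift}.
\end{proof}

\section{Frobenius matrices in twist families}
\label{sec:frob}

We begin with a standard description of mod $p$ cohomology in characteristic $p$.

\begin{prop}
\label{prop:duality}
For a lisse $\FF_p$-sheaf $\cF$ on $U$, the group $H^i_c(\ovU,\cF)$ vanishes for $i\ne d$. There is a natural Galois equivariant isomorphism
\[H^d_c(\ovU,\cF)\cong\big\{z\in\Hom_{\FF_q}(\cD_\cF,\ovF)\,:\,z(\eta)=z(C\eta)^p\text{ for all }\eta\big\}.\]
\end{prop}

\begin{proof}
Choose a projective compactification $\iota\colon U\to X$ whose boundary is cut out by an invertible ideal sheaf $I$, and choose a coherent extension $\cE_X\subseteq\iota_*\cE_\cF$. For large $j$, the map $\phi$ carries $I^j\cE_X$ into $I^{j+1}\cE_X$. This gives the Artin--Schreier sequence
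\[0\to\iota_!\cF\to I^j\cE_X\xrightarrow{\,1-\phi\,}I^j\cE_X\to0\]
of \'etale sheaves. The map $1-\phi$ is surjective on every finite dimensional $\ovF$-vector space, so $H^i_c(\ovU,\cF)$ is the group of $\phi$-invariants in $H^i(\overline{X},I^j\cE_X)$. Compare \cite[Fonctions $L$ mod $\ell^n$ et modulo $p$]{SGA}.

These identifications are compatible as $j$ grows. By Serre duality with compact supports \cite{Har}, the limit $\varprojlim_jH^i(\overline{X},I^j\cE_X)$ is dual to $H^{d-i}(\ovU,\cD_\cF)$, with $\phi$ adjoint to $C$. Since $U$ is affine, the proposition follows.
\end{proof}

Every such $z$ vanishes on the elements killed by a power of $C$, so the right hand side depends only on the periodic part of $\cD_\cF$. By Lang's theorem, the same formula defines an exact anti-equivalence from finite $\FF_q$-vector spaces with a bijective $p^{-1}$-linear operator to finite $\FF_p$-representations of $\operatorname{Gal}(\ovF/\FF_q)$; see \cite[Proposition 4.1.1]{Kat}. It takes $(W,C)$ to $H$.

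Now take $R$ to be a local $\Z_p$-algebra that is finitely generated as a $\Z_p$-module and has residue field $\FF_p$. Take $\chi\colon\pi_1(U)\to1+\mathfrak{m}_R$ to be a character of finite order. The complex $R\Gamma_c(\ovU,\cV\otimes_{\Z_p} R(\chi))$ is perfect, and its formation commutes with change of $R$ \cite[Rapport, \S4]{SGA}. By Proposition \ref{prop:duality}, its reduction modulo $\mathfrak{m}_R$ is concentrated in degree $d$. So
\[H_\chi=H^d_c\big(\ovU,\cV\otimes_{\Z_p} R(\chi)\big)\]
is free of rank $m$, and its formation also commutes with change of $R$. We call a basis of $H_\chi$ \emph{good} if it lifts our fixed basis of $H$.

\begin{defn}
\label{defn:partial}
Given $\gamma\in\End W$, the space $W\otimes\FF_p[y]/(y^2)$ with the operator $C(1+y\gamma)$ is an extension of $(W,C)$ by itself. Every such extension has this form. The anti-equivalence takes it to an extension of $H$ by itself, on which Frobenius has a matrix $M_0+yY$. We define $\partial(\gamma)$ to be the class of $Y$ modulo $\mathfrak{b}$.
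\end{defn}

The anti-equivalence induces an isomorphism of extension groups, so
\[\partial\colon\End W\to\Mat_m(\FF_p)/\mathfrak{b}\]
is a surjective homomorphism. Conjugating $C(1+y\gamma)$ by $1+y\gamma$ gives the operator $C(1+yC^{-1}\gamma C)$, so we also have $\partial(C^{-1}\gamma C)=\partial(\gamma)$.

\begin{defn}
\label{defn:increment}
Suppose we are given elements $f_B\in A$ indexed by some nonempty subsets $B$ of $[n]$. For $s\ge1$, define
\[\Theta_s=\prod_B\Big(1+y_B\sum_{e=0}^{s-1}f_B^{p^e}\Big)\ \in\ A\otimes R_n.\]
Extend $\tau$ to be $R_n$-linear. We say that $(f_B)_B$ \emph{has increment} $\gamma\in\End W$ if, for all large $s$,
\begin{enumerate}
\item we have $\tau(\Theta_s)=1+y\gamma_s$ for some $\gamma_s\in\End W$, and
\item the element $\gamma_{s+1}-\gamma_s$ is conjugate to $\gamma$ by a power of $C$.
\end{enumerate}
\end{defn}

\begin{prop}
\label{prop:increment}
Suppose $(f_B)_B$ has increment $\gamma$, and define $\chi\colon\pi_1(U)\to R_n^\times$ by
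\[\chi(\sigma)=\prod_B\big(1+y_B\langle\sigma,f_B\rangle\big).\]
Then $H_\chi$ has a good basis in which Frobenius has matrix $M_0+yY$, with $Y\equiv\partial(\gamma)\bmod\mathfrak{b}$.
\end{prop}

\begin{proof}
Write $R=R_n$, and let $\phi$, $C$, and $\pr$ act $R$-linearly. If $\xi_B-\xi_B^p=f_B$, the element $\xi=\prod_B(1+y_B\xi_B)$ satisfies $\xi=\Theta_1\phi(\xi)$, and $\pi_1(U)$ acts on it through $\chi$. So the module attached to $\cF=(\cV/p)\otimes R(\chi)$ is $\cE\otimes R$ with the endomorphism $\Theta_1\phi$.

Identify $R$ with its $\FF_p$-dual using the coefficient of $y$ in a product. Then $\cD_\cF$ is $\cD\otimes R$ with the operator $\Psi=C\circ\Theta_1$. Take $W_R$ to be its periodic part. By Proposition \ref{prop:duality}, $H_\chi$ is the module of $\FF_q\otimes R$-linear maps $z\colon W_R\to\ovF\otimes R$ satisfying $z=\phi\circ z\circ\Psi$.

The module $(\cD\otimes R,\Psi)$ is an iterated extension of $2^n$ copies of $(\cD,C)$. Taking periodic parts is exact, so $W_R$ and $W\otimes R$ have the same size. For large $s$, the map $\Psi^s=C^s\circ\Theta_s$ carries $W\otimes R$ into $W_R$, and on $W\otimes R$ we have
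\[\pr\circ\,\Psi^s=C^s\,\tau(\Theta_s).\]
This composition is bijective. So $\pr\colon W_R\to W\otimes R$ is surjective, and hence it is an isomorphism. It reduces to the identity of $W$ modulo $\mathfrak{m}_R$, and it carries $\Psi$ to
\[C^{s+1}\,\tau(\Theta_{s+1})\,\tau(\Theta_s)^{-1}\,C^{-s}=C\big(1+y\,C^s(\gamma_{s+1}-\gamma_s)C^{-s}\big).\]
This operator is defined over the subring $\FF_p[y]/(y^2)$, and the result follows from Definition \ref{defn:partial}.
\end{proof}

\section{Algebra and combinatorics for cubes}
\label{sec:cubes}

Fix an admissible polynomial $F$, and take $w$ to be the greatest weight of its monomials. Expanding the exponents in base $p$ writes a monomial of weight $v$ as a product of $v$ additive functions $X_\kappa^{p^\rho}$. So every $(w+1)$-fold difference of $F\colon A^r\to A$ vanishes. Every $w$-fold difference is constant, and it is additive in each of its directions.

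\begin{notat}
\label{notat:fB}
Given $k\ge1$, take $n=kw$. Given a tuple $\bg=(g_1,\dots,g_n)$ of elements of $A^r$, we take
\[f_B=\Delta_BF\in A\quad\text{for each }B\subseteq[n]\text{ with }\#B=w.\]
We say that $\bg$ has increment $\gamma$ if $(f_B)_B$ does.
\end{notat}

The following result will be proved in Section \ref{sec:diag}. In the rest of this section, we show that it implies Theorem \ref{thm:main}.

\begin{thm}
\label{thm:diag}
Choose $k\ge1$ and a nonzero homomorphism $\lambda\colon\End W\to\FF_p$. Choose $N\ge1$, with $N=1$ if $n=1$. Then there are elements $g_i^\alpha\in A^r$ for $i\in[n]$ and $\alpha\in[N]$, and there is $\gamma\in\End W$ with $\lambda(\gamma)\ne0$, such that the tuple
\[\big(g_1^{\alpha_1},\dots,g_n^{\alpha_n}\big)\]
has increment $\gamma$ if $\alpha_1=\dots=\alpha_n$, and has increment $0$ otherwise.
\end{thm}

\subsection{A universal matrix}

Fix a finite subgroup $V$ of $A^r$ and an element $g_0\in A^r$. Take $A'$ to be the subgroup of $A$ generated by $F(g_0+V)$, and take $G=\Hom(A',\FF_p)$. The pairing $\langle\ ,\ \rangle$ gives a homomorphism $\pi_1(U)\to G$, which we view as a character $\chi_G$ with values in $\Z_p[G]$.

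Fix a complement $\mathfrak{c}$ to $\mathfrak{b}$ in $\Mat_m(\FF_p)$, and take $I$ to be the augmentation ideal of $\FF_p[G]$. The next lemma is a form of Arnold's normal form for families of matrices \cite{Arn}.

\begin{lem}
\label{lem:normal}
There is a good basis of $H_{\chi_G}$ in which the matrix $\mathbf{M}$ of Frobenius lies in $M_0+\mathfrak{c}\otimes I$ modulo $p$.
\end{lem}

\begin{proof}
Suppose that $\mathbf{M}$ lies in $M_0+\mathfrak{c}\otimes I+\Mat_m(I^j)$ modulo $p$. This holds for $j=1$. Conjugation by a lift of $1+Y$ with $Y\in\Mat_m(I^j)$ adds $YM_0-M_0Y$ modulo $I^{j+1}$, so we may pass from $j$ to $j+1$. Since $I$ is nilpotent, the process terminates.
\end{proof}

Fix such a basis, and write $\mathbf{M}=\sum_{\sigma\in G}M_\sigma[\sigma]$ with $M_\sigma\in\Mat_m(\Z_p)$. By change of coefficients, the matrix
\[M_g=\sum_{\sigma\in G}M_\sigma\,\zeta^{\sigma(F(g))}\]
is a valid choice of $M(F(g))$ for each $g\in g_0+V$.

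For $\bg\in V^n$, define
\[T(\bg)=\sum_{\sigma\in G}M_\sigma\sum_{\mathscr{P}}\ \prod_{B\in\mathscr{P}}\sigma(f_B)\ \in\ \Mat_m(\FF_p),\]
where $\mathscr{P}$ runs over the partitions of $[n]$ into $k$ sets of size $w$. The map $T$ is multilinear.

\begin{lem}
\label{lem:top}
Take $\bg\in V^n$.
\begin{enumerate}
\item For all $g\in g_0+V$, we have $\Delta_{[n]}M_g\equiv\omega^k\,T(\bg)\bmod\omega^{k+1}$.
\item If $\bg$ has increment $\gamma$, then $T(\bg)\equiv\partial(\gamma)\bmod\mathfrak{b}$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\sigma\in G$, and write $P=\sigma\circ F$. For $\epsilon\in\{0,1\}^n$, put $\epsilon_B=\prod_{i\in B}\epsilon_i$. Newton's formula gives
\[\zeta^{P(g+\sum_i\epsilon_ig_i)}=\zeta^{P(g)}\prod_{1\le\#B\le w}\Big(1+\epsilon_B\big(\zeta^{\Delta_BP(g)}-1\big)\Big).\]
The $n$-fold difference is the coefficient of $\epsilon_{[n]}$ after we expand using $\epsilon_i^2=\epsilon_i$. It is a sum over the collections of sets $B$ that cover $[n]$, and each set contributes a factor divisible by $\omega$. A covering has at least $k$ members, with equality exactly when it is a partition into sets of size $w$. Since $\zeta^a-1\equiv a\omega\bmod\omega^2$, part (1) follows.

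For (2), consider the ring homomorphism $\Z_p[G]\to R_n$ taking $[\sigma]$ to $\prod_B(1+y_B\sigma(f_B))$. It takes $\chi_G$ to the character $\chi$ of Proposition \ref{prop:increment}. It takes $\mathbf{M}$ to a matrix
\[M'=M_0+\sum_{J\ne\emptyset}y_JT_J\quad\text{with}\quad T_J\in\mathfrak{c}\quad\text{and}\quad T_{[n]}=T(\bg).\]
By that proposition, there is a matrix $Z=1+\sum_{J\ne\emptyset}y_JZ_J$ such that
\[M'Z=Z(M_0+yY)\quad\text{with}\quad Y\equiv\partial(\gamma)\bmod\mathfrak{b}.\]

Suppose $T_{J'}=0$ for all nonempty proper subsets $J'$ of some $J\ne[n]$. Comparing coefficients of $y_J$ gives $T_J=Z_JM_0-M_0Z_J$, so $T_J$ lies in $\mathfrak{b}\cap\mathfrak{c}=0$. By induction, $T_J=0$ for every $J\ne[n]$. Comparing coefficients of $y$ now gives $T_{[n]}\equiv Y\bmod\mathfrak{b}$.
\end{proof}

\subsection{Theorem \ref{thm:diag} implies Theorem \ref{thm:main}}

We may assume $m\ge1$. Averaging over congruence classes approximates $\Phi$ uniformly by locally constant invariant functions, so we may also assume that $\Phi$ is locally constant. Fix $M_1\in\sM$, and write $\Phi$ as a finite sum
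\[\Phi(M)=\sum_\psi\widehat{\Phi}(\psi)\,\psi(M-M_1)\]
over continuous characters $\psi$ of the additive group $\omega\Mat_m(\OO)$. The trivial character contributes $\int\Phi$.

Take a nontrivial $\psi$ with $\widehat\Phi(\psi)\ne0$. There is a unique $k\ge1$ and a nonzero homomorphism $\lambda_0\colon\Mat_m(\FF_p)\to\FF_p$ with
\[\psi(\omega^kY)=e_p\big(\lambda_0(Y\bmod\omega)\big)\quad\text{for all }Y\in\Mat_m(\OO),\]
where $e_p(x)=\exp(2\pi ix/p)$.

Conjugating $M\in\sM$ by $1+\omega^kY$ adds $\omega^k(YM_0-M_0Y)$ to it modulo $\omega^{k+1}$. This substitution preserves $\Phi$ and Haar measure. Applying it in the integral that defines $\widehat\Phi(\psi)$, we find that $\lambda_0$ kills $\mathfrak{b}$. So $\lambda=\lambda_0\circ\partial$ is well defined, and it is nonzero because $\partial$ is surjective.

Apply Theorem \ref{thm:diag} to $k$, $\lambda$, and some $N$. Take $V=V_j$, with $j$ large enough that $V$ contains all the $g_i^\alpha$, and take any $g_0$. For $x_1,\dots,x_n\in\FF_p^N$, put $g_i(x_i)=\sum_\alpha x_{i\alpha}g_i^\alpha$. By multilinearity and Lemma \ref{lem:top} (2),
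\begin{equation}
\label{eq:diagonal}
\lambda_0\big(T(g_1(x_1),\dots,g_n(x_n))\big)=\lambda(\gamma)\sum_{\alpha=1}^Nx_{1\alpha}\cdots x_{n\alpha}.
\end{equation}

Write $\Xi(g)=\psi(M_g-M_1)$, and write $\mathbb{E}$ for an average. Then
\[\mathbb{E}_{g\in g_0+V}\ \Xi(g)=\mathbb{E}_{g\in g_0+V}\ \mathbb{E}_{x_1,\dots,x_n}\ \Xi\Big(g+\sum_ig_i(x_i)\Big).\]
Apply the Cauchy--Schwarz inequality once for each $x_i$. By Lemma \ref{lem:top} (1) and \eqref{eq:diagonal}, we get
\[\big|\mathbb{E}_g\,\Xi(g)\big|^{2^n}\le\mathbb{E}_{x_1,\dots,x_n}\ e_p\Big(\lambda(\gamma)\sum_\alpha x_{1\alpha}\cdots x_{n\alpha}\Big)=\Big(1-(1-1/p)^{n-1}\Big)^N.\]
The right hand side is $0$ if $n=1$, and otherwise it tends to $0$ as $N$ grows. The lower bound needed on $j$ does not depend on $g_0$, so the theorem follows. \qed

\section{Constructing a diagonal}
\label{sec:diag}

In this section we prove Theorem \ref{thm:diag}. Since $\lambda$ is nonzero, so is $W$.

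\begin{notat}
Take $cX^\mu$ to be a term of $F$ as in Definition \ref{defn:admissible}. Expanding the exponents in base $p$, write
\[X^\mu=\prod_{j=1}^wX_{\kappa_j}^{p^{\rho_j}}\quad\text{with}\quad\rho_1=0.\]
No factor is repeated $p$ times. So the number $\beta$ of permutations of $[w]$ that preserve the list of factors is prime to $p$.

Choose $D\ge1$ so that every exponent in $F$ is less than $p^D$. Split $[n]$ into the $k$ \emph{standard blocks} $\{vw+1,\dots,vw+w\}$, where $0\le v<k$. For $i=vw+j$ with $j\in[w]$, define
\[\kappa(i)=\kappa_j\quad\text{and}\quad e_i^0=2vD+\rho_j.\]
Note that $e_1^0=0$. Finally, take $c^*=\prod_{v<k}\phi^{2vD}(c)$, which is nonzero.
\end{notat}

\begin{ctn}
\label{ctn:graph}
We build a directed multigraph on $[n]$. Its edges are numbered $1,\dots,h$, and edge $t$ carries a label $(a_t,b_t)\in A_0\times A_0$.

For each ordered pair $(i,j)$ of distinct vertices, we include $n$ \emph{special edges} from $i$ to $j$. These are labeled by the pair $(a_*,b_*)$ from Corollary \ref{cor:pairs}, and they receive the odd numbers. We also include equally many \emph{free edges} from $1$ to $2$ as there are special edges in total, and these receive the even numbers. If $n=1$, there are no edges.

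We choose the labels of the free edges, together with an element $u\in A$, so that
\[\Pi=\tau(a_hb_h)\cdots\tau(a_1b_1)\cdot\tau(uc^*)\]
satisfies $\lambda(\Pi)\ne0$. To see that this is possible, put $\theta=\tau(a_*b_*)$. Since $\theta$ is nonzero and $\End W$ is a simple ring, the products
\[\gamma_{h/2}\,\theta\cdots\gamma_1\,\theta\,\gamma_0\quad\text{with}\quad\gamma_0,\dots,\gamma_{h/2}\in\End W\]
generate $\End W$ as a group. By Proposition \ref{prop:onto} and Corollary \ref{cor:pairs} (1), each of them is a sum of products of the form $\Pi$.

Take $\Sigma$ to consist of $u$, the entries of the labels, and the coefficients of $F$. Take $L$ to be the integer that Proposition \ref{prop:factor} gives for products of at most $2h+k+1$ factors. Put $D_0=2kD$, and choose a multiple $Q$ of $\nu$ with
\[Q>3L+2D_0.\]
For each $\alpha\in[N]$, give edge $t$ the \emph{position} $P_t^\alpha=3^{(\alpha-1)h+t}Q$. Define
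\[u_i^\alpha=\prod_{t\text{ leaving }i}\phi^{P_t^\alpha-e_i^0}(a_t)\ \cdot\prod_{t\text{ entering }i}\phi^{P_t^\alpha-e_i^0}(b_t)\]
for $i\ne1$, and define $u_1^\alpha$ by the same formula with an extra factor of $u$. We take $g_i^\alpha\in A^r$ to have entry $u_i^\alpha$ in coordinate $\kappa(i)$ and $0$ elsewhere.
\end{ctn}

Take $\mathcal{P}$ to be the set consisting of $0$ and all the positions. Looking at base $3$ expansions gives the following property.

\begin{itemize}
\item[$(*)$] As $(P,P')$ runs over the ordered pairs of distinct elements of $\mathcal{P}$, the differences $P-P'$ are distinct nonzero multiples of $Q$.
\end{itemize}

\subsection{Terms and their levels}

Fix $\alpha_1,\dots,\alpha_n\in[N]$, write $u_i=u_i^{\alpha_i}$, and define $f_B$ and $\Theta_s$ from the tuple $(g_i^{\alpha_i})_i$.

The element $f_B$ is a sum over the terms $c'X^{\mu'}$ of $F$ of weight $w$, and over the bijections from $B$ to the $w$ additive factors of $X^{\mu'}$. A bijection contributes only if it takes each $i$ to a factor of the form $X_{\kappa(i)}^{p^{\rho(i)}}$. In that case it contributes $c'\prod_{i\in B}\phi^{\rho(i)}(u_i)$.

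So, for a nonempty $J\subseteq[n]$, the coefficient of $y_J$ in $\Theta_s$ is a sum of \emph{terms}. A term is specified by
\begin{itemize}
\item a partition of $J$ into sets $B$ of size $w$, and
\item for each $B$, a shift $e_B\in\{0,\dots,s-1\}$, a term $c_BX^{\mu_B}$ of $F$ of weight $w$, and a contributing bijection.
\end{itemize}
Putting $e_i=e_B+\rho(i)$ for $i\in B$, the value of the term is
\[\prod_B\phi^{e_B}(c_B)\cdot\prod_{i\in J}\phi^{e_i}(u_i).\]

We call $\delta_i=e_i-e_i^0$ the \emph{offset} of $i$. The value is a product of at most $2h+k+1$ factors $\phi^l(a)$ with $a\in\Sigma$, and we call $l$ the \emph{level} of such a factor. There are two kinds.
\begin{itemize}
\item For $i\in J$ and an edge $t$ incident to $i$, there is an \emph{edge factor} of $i$ at level $\delta_i+P_t^{\alpha_i}$.
\item The remaining \emph{base factors} come from $u$ and the $c_B$. Each has level within $D_0$ of $\delta_j$ for some $j\in J$.
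\end{itemize}

By Proposition \ref{prop:factor}, $\tau$ is multiplicative across any gap of size at least $L$ in the list of levels. The higher factors are written on the left.

\begin{lem}
\label{lem:rigid}
Suppose $\tau$ does not kill the value of a given term. Then $J=[n]$, all the $\alpha_i$ are equal, and all the offsets $\delta_i$ are equal.
\end{lem}

\begin{proof}
There is nothing to prove if $n=1$, so assume $n\ge2$. The labels lie in $A_0$. By \eqref{eq:shift} and multiplicativity across gaps, every edge factor must then have some other factor within distance $L$ of its level. Choose one, and call it the partner.

Fix $i\in J$, and consider an edge factor of $i$ with position $P$. Its partner is either an edge factor of some $j\in J$ with some position $P'$, or a base factor whose level is within $D_0$ of some $\delta_j$. In the second case we put $P'=0$. In both cases,
\begin{equation}
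\label{eq:near}
\big|(P-P')-(\delta_j-\delta_i)\big|\le L+D_0.
\end{equation}
Call the edge factor \emph{accidental} if $P'\ne P$. Since $Q>2(L+D_0)$, property $(*)$ shows that, for each $j$, at most one pair $(P,P')$ with $P\ne P'$ satisfies \eqref{eq:near}. For $j=i$ there is no such pair. So $i$ has at most $n-1$ accidental edge factors.

Now take any $j\ne i$ in $[n]$. There are $n$ special edges from $i$ to $j$, so one of them gives an edge factor of $i$ that is not accidental. Its partner has the same position $P_t^{\alpha_i}$, and the position determines both $t$ and $\alpha_i$. The partner must then be the edge factor at the other end of $t$. It follows that
\[j\in J,\qquad\alpha_j=\alpha_i,\qquad\text{and}\qquad|\delta_j-\delta_i|\le L.\]

So $J=[n]$, all the $\alpha_i$ equal some $\alpha$, and any two offsets differ by at most $L$. The two factors of edge $t$ have levels within $L$ of $\delta_1+P_t^\alpha$, and the base factors have levels within $L+D_0$ of $\delta_1$. By the choice of $Q$, these groups of factors are separated by gaps larger than $L$. Hence $\tau$ is nonzero on the product of each group.

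Suppose $\delta_j>\delta_i$. By \eqref{eq:shift}, the group coming from a special edge from $i$ to $j$ is sent to a conjugate of
\[\tau\big(a_*\cdot\phi^{\delta_j-\delta_i}(b_*)\big).\]
This is zero by Corollary \ref{cor:pairs} (2), which is a contradiction. So all the offsets are equal.
\end{proof}

\begin{lem}
\label{lem:count}
Suppose all the $\alpha_i$ equal $\alpha$, and take $\delta\in\Z$. There are exactly $\beta^k$ terms with $J=[n]$ and all offsets equal to $\delta$ if
\[0\le\delta\le s-1-2(k-1)D,\]
and there are none otherwise. The map $\tau$ takes the value of each to $C^{-\delta}\,\Pi\,C^\delta$.
\end{lem}

\begin{proof}
In such a term, $e_i=e_i^0+\delta$ for all $i$. If $i$ and $j$ lie in the same set $B$, then $|e_i-e_j|<D$. If they lie in different standard blocks, then $|e_i^0-e_j^0|>D$. So the partition consists of the standard blocks.

Consider the standard block $B$ with index $v$, and put $e=\delta+2vD-e_B$. The element $vw+j$ is matched with the factor $X_{\kappa_j}^{p^{\rho_j+e}}$, so $\mu_B=p^e\mu$. Since $\rho_1=0$, we have $e\ge0$, and admissibility then gives $e=0$. So $c_BX^{\mu_B}=cX^\mu$ and $e_B=\delta+2vD$, and there are $\beta$ choices for the bijection. The conditions $0\le e_B\le s-1$ give the stated range for $\delta$.

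Each of these terms has the value
\[\phi^\delta\Big(uc^*\prod_{t=1}^h\phi^{P_t^\alpha}(a_tb_t)\Big).\]
The positions increase with $t$ and are multiples of $\nu$. The last claim then follows from \eqref{eq:shift} and multiplicativity across gaps.
\end{proof}

\subsection{The proof of Theorem \ref{thm:diag}}

Take $\gamma=\beta^k\Pi$, so that $\lambda(\gamma)\ne0$. If the $\alpha_i$ are not all equal, Lemma \ref{lem:rigid} gives $\tau(\Theta_s)=1$, and the tuple has increment $0$. If they are all equal, Lemmas \ref{lem:rigid} and \ref{lem:count} give
\[\tau(\Theta_s)=1+y\sum_{\delta=0}^{s-1-2(k-1)D}C^{-\delta}\gamma\,C^\delta,\]
and the tuple has increment $\gamma$. This proves Theorem \ref{thm:diag}, and with it Theorem \ref{thm:main}. \qed

\section{Ranks and class groups}
\label{sec:apps}

In this section we take $\cV=\Z_p$.

\begin{lem}
\label{lem:null}
Take $Z\subseteq\sM$ to be the zero set of a nonzero conjugation invariant polynomial on $\Mat_m(\overline{\QQ}_p)$. Then the set of $g$ with $M(F(g))\in Z$ has density $0$.
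\end{lem}

\begin{proof}
The set $Z$ is compact and has Haar measure $0$. The sets $Z+\omega^k\Mat_m(\OO)$ are open, closed, and $\Gamma$-invariant, and their measures tend to $0$. Apply Theorem \ref{thm:main} to their indicator functions.
\end{proof}

Corollary \ref{cor:sums} follows by applying this lemma to the discriminant of the characteristic polynomial and to the polynomials $\det(\alpha-M)$.

\begin{proof}[Proof of Theorems \ref{thm:elliptic} and \ref{thm:abelian}]
We may assume that $\mathcal{A}$ is simple. Take $\Upsilon\in\QQ_p[x]$ to be the characteristic polynomial of Frobenius on $H^1(\overline{\mathcal{A}},\QQ_p)$. Its degree is the $p$-rank of $\mathcal{A}$, which is positive.

Given $f\in A$, take $Y\to U$ to be the cover $z^p-z=f$, and take $Y'$ to be its smooth compactification. Suppose the rank of $\mathcal{A}$ grows in $K_f$. Then $\mathcal{A}(K_f)$ contains a point of infinite order whose trace to $K$ is zero. This point is a morphism $Y'\to\mathcal{A}$ that is nonconstant on some component. Since $\mathcal{A}$ is simple, the Jacobian of $Y'$ maps onto $\mathcal{A}$. Pullback therefore embeds $H^1(\overline{\mathcal{A}},\QQ_p)$ in the trace zero part of $H^1(\overline{Y'},\QQ_p)$.

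That part is a quotient of the trace zero part of $H^1_c(\overline{Y},\QQ_p)$, which is $H^1_c(\ovU,\cL_f)[1/p]$. So $\Upsilon(M(f))$ is not invertible. By Lemma \ref{lem:null}, this happens with $f=F(g)$ only for a set of $g$ of density $0$. This proves Theorem \ref{thm:abelian}.

For Theorem \ref{thm:elliptic}, take $\mathcal{A}$ to be the ordinary curve $y^2+xy=x^3+b$. The rank of $\mathcal{A}(K_{F(g)})$ is the sum of the ranks of $\mathcal{A}(K)$ and $E_g(K)$, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:class}]
Write $\iota\colon U\to\mathbb{P}^1$ for the inclusion and $\overline{S}$ for the set of geometric points over $S$. Since $H^i(\mathbb{P}^1_{\ovF},\FF_p)=0$ for $i\ge1$, we have
\[H\cong\FF_p^{\overline{S}}/\FF_p\cong\FF_p^{\overline{S}\setminus\{\infty\}}.\]
This is a permutation module with $\#S-1$ orbits, so $M_0-1$ has corank $\#S-1=r_1$.

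We first check that $K_{F(g)}$ is ramified at every place of $S$ for $100\%$ of $g$. Consider the exact sequence
\[0\to H^0(\ovU,\cL_f)\to\bigoplus_{x\in\overline{S}}(\iota_*\cL_f)_x\to H^1_c(\ovU,\cL_f).\]
If $K_f$ is unramified at some place of $S$, then the last map has nonzero image, since $\#\overline{S}\ge2$. On this image, Frobenius has order dividing $e=p\prod_{v\in S}\deg v$. So $\det(M(f)^e-1)=0$, and Lemma \ref{lem:null} applies.

Now suppose $K_f$ is ramified throughout $S$, and take $Y'$ as in the previous proof. The direct image of $\Z_p$ under $Y'\to\mathbb{P}^1$ is an extension of $\iota_!\cL_f$ by $\Z_p$. Hence
\[H^1(\overline{Y'},\Z_p)\cong H^1_c(\ovU,\cL_f).\]
The left hand side is dual to the Tate module of the $p$-power torsion points of the Jacobian of $Y'$. The group $\Cl_f$ is the cokernel of Frobenius minus $1$ on that Tate module. Duality preserves elementary divisors, so $\Cl_f$ is isomorphic to the cokernel of $M(f)-1$.

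The first $j$ ranks of this cokernel depend only on $M(f)$ modulo $\omega^j$. By Theorem \ref{thm:main}, we may compute their distribution with $M(f)$ replaced by a Haar random $M\in\sM$. Row and column operations reduce $M-1$ to the direct sum of an identity matrix and a matrix $\omega Y_1$, where $Y_1$ is Haar random in $\Mat_{r_1}(\OO)$. The $\omega^2$-rank is the corank of $Y_1$ modulo $\omega$, and it equals $r_2$ with probability $P(r_2\,|\,r_1)$. Conditionally on $Y_1$ modulo $\omega$, the same operations reduce $Y_1$ to the direct sum of an identity matrix and $\omega Y_2$, with $Y_2$ Haar random in $\Mat_{r_2}(\OO)$. Continuing in this way gives the theorem.
\end{proof}

\end{document}
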